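\documentclass[11pt, reqno]{amsart}
\usepackage{amssymb,latexsym}
\usepackage{enumerate}
\usepackage{hyperref}
\usepackage[margin=1in]{geometry}

\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Corollary}[Theorem]{Corollary}

\newcommand{\RR}{\mathbb R}
\newcommand{\CC}{\mathbb C}
\newcommand{\FF}{\mathbb F}
\newcommand{\PP}{\mathbb P}
\newcommand{\cG}{\mathcal G}
\newcommand{\fg}{\mathfrak g}
\newcommand{\fh}{\mathfrak h}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\SO}{\mathrm{SO}}
\newcommand{\SU}{\mathrm{SU}}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\Ad}{Ad}
\newcommand{\ip}[2]{\langle #1,#2\rangle}

\begin{document}

\baselineskip=17pt

\title{On trace sets of hyperbolic lattices with reflections}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that a cocompact lattice in $\SU(n,1)$, $n\geq 2$, or in $\SO_0(n,1)$, $n\geq 4$, is arithmetic if it is commensurated by a reflection and every unit disc contains a bounded number of its traces. In the real case traces are taken in the spin representation, and it is enough that there are at most $X^{1+o(1)}$ of them up to $X$. This establishes higher-dimensional forms of conjectures of Sarnak and Schmutz for such lattices.

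The proof is a sum-product argument, in which a set of matrix coefficients is measured with two different absolute values.
\end{abstract}

\maketitle

\section{Introduction}

Let $\Gamma$ be a lattice in $\SL_2(\RR)$. The \textit{trace set} of $\Gamma$ is
$$\Tr(\Gamma):=\{\tr\gamma:\gamma\in\Gamma\}.$$
A set of complex numbers has \textit{bounded clustering} if the number of its elements in a unit disc is bounded independently of the disc. Luo and Sarnak \cite{LS} showed that the trace set of an arithmetic lattice has this property, and Sarnak \cite{Sa} conjectured the converse. Schmutz \cite{Sc} conjectured that arithmeticity already follows from the weaker condition
\begin{equation}\label{eq:linear}
|\Tr(\Gamma)\cap[-X,X]|=O(X).
\end{equation}
For lattices with cusps, Sarnak's conjecture was proved by Geninska and Leuzinger \cite{GL} and extended to dimension three by Hao \cite{H1}.

\begin{Theorem}\label{thm:known}
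A non-uniform lattice in $\SL_2(\RR)$ or $\SL_2(\CC)$ whose trace set has bounded clustering is arithmetic.
\end{Theorem}

Hao \cite{H2} went on to show that \eqref{eq:linear} suffices for non-uniform lattices in $\SL_2(\RR)$. These proofs use unipotent elements to find arithmetic progressions of traces, and a cocompact lattice has no such elements. More recently, Bogachev \cite{Bo} proved the companion conjecture in which distinct traces are assumed to be separated by a positive gap.

In \cite{H2}, Hao asked for characterisations of this kind in higher dimensions, with a suitable notion of trace. Here we obtain them for cocompact lattices which have a reflection symmetry. We treat the following two cases together:
\begin{align*}
\FF&=\RR, & n&\geq 4, & G&=\SO_0(n,1), & \tau(g)&:=\left(2^{1-n}\det(1+g)\right)^{1/2},\\
\FF&=\CC, & n&\geq 2, & G&=\SU(n,1), & \tau(g)&:=\tr g.
\end{align*}
In the real case $\tau$ is a constant multiple of the absolute value of the spin character. For $n=2$ the same formula gives the absolute value of the trace in $\SL_2(\RR)$. For a lattice $\Gamma\subset G$ we put $\Tr(\Gamma):=\tau(\Gamma)$.

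Let $\ip{\cdot}{\cdot}$ be the form of signature $(n,1)$ on $\FF^{n+1}$ preserved by $G$. A \textit{reflection} is a map
\begin{equation}\label{eq:reflection}
r(x)=x+(\omega-1)\ip{x}{e}e,
\end{equation}
where $\ip{e}{e}=1$ and $\omega\neq1$ is a root of unity in $\FF$. It \textit{commensurates} $\Gamma$ if $\Gamma\cap r\Gamma r^{-1}$ has finite index in $\Gamma$. Our main result is the following.

\begin{Theorem}\label{thm:main}
Let $\Gamma\subset G$ be a cocompact lattice which is commensurated by a reflection. If $\Tr(\Gamma)$ has bounded clustering, then $\Gamma$ is arithmetic. When $\FF=\RR$, the same conclusion holds if
$$|\Tr(\Gamma)\cap[0,X]|\leq X^{1+o(1)}.$$
\end{Theorem}

The reflection need not belong to $\Gamma$, so torsion-free lattices are allowed. The theorem applies to every lattice commensurable with a cocompact Coxeter group. It applies to doubles of compact hyperbolic manifolds with totally geodesic boundary, which include non-arithmetic examples in every dimension \cite{GPS,BT}. It also applies to the commensurability classes of the cocompact complex hyperbolic lattices of Mostow \cite{Mo}, Deligne--Mostow \cite{DM} and Deraux--Parker--Paupert \cite{DPP}.

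In the other direction, an arithmetic lattice defined by a quadratic or Hermitian form has a subgroup of finite index with bounded clustering, for the same reason as in \cite{LS}: up to sign, its traces lie in a fixed fractional ideal and are bounded at all other archimedean places.

Theorem \ref{thm:main} comes from a lower bound for the number of distances between mirrors. With $e$ as in \eqref{eq:reflection}, define
$$f:=\dim_\RR\FF,\qquad t(\gamma):=\ip{\gamma e}{e},\qquad \Theta(X):=\{|t(\gamma)|:\gamma\in\Gamma\}\cap[0,X].$$
When $|t(\gamma)|>1$, this number is the hyperbolic cosine of the distance between the mirrors of $r$ and $\gamma r\gamma^{-1}$. For the arithmetic examples above, $|\Theta(X)|=O(X^f)$. Without arithmeticity there is a power gain.

\begin{Theorem}\label{thm:mirrors}
Let $\Gamma\subset G$ be a non-arithmetic cocompact lattice normalised by the reflection \eqref{eq:reflection}. Then there is $\delta>0$ such that
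$$|\Theta(X)|\geq X^{f+\delta}$$
for arbitrarily large $X$.
\end{Theorem}

For a surface, \eqref{eq:linear} says that there are $O(e^{L/2})$ distinct lengths of closed geodesics up to $L$. In this language we have the following consequence.

\begin{Corollary}\label{cor:lengths}
Let $M$ be a closed orientable non-arithmetic real hyperbolic manifold of dimension $n\geq4$. Suppose that some non-trivial isometry of $M$ fixes a hypersurface pointwise. Then there is $\delta>0$ such that, for arbitrarily large $L$, the closed geodesics of $M$ with trivial holonomy have at least $e^{(1/2+\delta)L}$ distinct lengths in $[0,L]$.
\end{Corollary}

We do not obtain an explicit $\delta$. The reflection is essential to our method, and we leave open the case of cocompact lattices without one. In particular, we make no claim about Sarnak's original conjecture for cocompact Fuchsian groups.

\subsection{Outline of the proof}

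Suppose that $|\Theta(X)|\leq X^{f+o(1)}$, and let $h$ be a loxodromic commutator $\gamma r\gamma^{-1}r^{-1}$. For any $g$, the numbers $t(h^jg)$ satisfy a linear recurrence of order two. This takes the place of the arithmetic progressions available in the non-uniform case. Such recurrences also appear, for a different purpose, in \cite{H2}.

The vector $ge$ lies on a quadric. Once most of its coordinates are fixed, the rest satisfy a multiplicative equation $y\bar y=c$, which has few solutions by the divisor bound. Comparing with the number of lattice points, we find that $t(g)$ and $t(hg)$ are essentially independent as $g$ ranges over elements of norm about $X$. Their linear combination $t(h^2g)$ takes few values, and so we obtain a set $Q$ of about $X^f$ numbers of size $O(X)$ with a small sum set.

Next we use the recurrence with $j$ proportional to $\log X$. This gives a number $\zeta$ of size $X^{1/4}$ such that $Q$ agrees with $Q_0+\zeta Q_0$ up to a few translates, where $Q_0$ consists of the elements of $Q$ of size at most $X^{3/4}$. The sets $Q$ and $Q_0$ can be taken to be the same for all $h$, although $\zeta$ varies. If $\Gamma$ is not arithmetic, then two choices of $h$ give values of $\zeta$ which have very different sizes at a second place of the number field. The two descriptions of $Q$ are incompatible at that place.

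\subsection{Notation}

We take $\ip{x}{y}=-x_0\bar y_0+x_1\bar y_1+\dots+x_n\bar y_n$ and $o=(1,0,\dots,0)$. We write $|x|$ for the Euclidean norm and $\|g\|$ for the corresponding operator norm. Hyperbolic distance is normalised so that $d(o,go)=\log\|g\|$. Put $m=n-1$ if $\FF=\RR$ and $m=n$ if $\FF=\CC$. For $Y\geq2$, the set $\{g\in G:\|g\|\leq Y\}$ has Haar measure $\asymp Y^{fm}$.

The parameter $X$ tends to infinity, and most of our sets depend on it. The constants $c,C>0$, and those implied by $O$, $\ll$ and $\asymp$, do not depend on $X$ and may change from line to line. We write $U\lessapprox V$ for $U\leq X^{o(1)}V$. For sets, $A\prec B$ means that $A$ is covered by $X^{o(1)}$ translates of $B$. If $k$ is a fixed positive integer, $kA$ denotes the $k$-fold sum set.

\section{Background on lattices with reflections}\label{sec:background}

Until the end of the proof of Theorem \ref{thm:mirrors}, $\Gamma$ is a cocompact lattice normalised by the reflection \eqref{eq:reflection}. By the Borel density theorem, every subgroup of finite index in $\Gamma$ acts irreducibly on $\CC^{n+1}$ and on the complexified Lie algebra $\fg_\CC$ of $G$, which is simple. In particular, $\Gamma e$ spans $\FF^{n+1}$.

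\begin{Lemma}\label{lem:commutator}
For $\gamma\in\Gamma$, the commutator $c_\gamma:=\gamma r\gamma^{-1}r^{-1}$ lies in $\Gamma$ and has eigenvalues $\lambda,\lambda^{-1},1,\dots,1$, where
\begin{equation}\label{eq:eigen}
\lambda+\lambda^{-1}=2+|\omega-1|^2\left(|t(\gamma)|^2-1\right).
\end{equation}
The set $\Theta(1)$ is finite. If $|t(\gamma)|>1$ and $h=c_\gamma$, then we may take $\lambda>1$, the vectors $e$ and $h^{-1}e$ span a plane of signature $(1,1)$, and for all $g\in\Gamma$ and $j\geq1$,
\begin{equation}\label{eq:recurrence}
t(h^jg)=U_j\,t(hg)-U_{j-1}\,t(g),\qquad U_j:=\frac{\lambda^j-\lambda^{-j}}{\lambda-\lambda^{-1}}.
\end{equation}
\end{Lemma}

\begin{proof}
We have $c_\gamma\in\Gamma$ since $r$ normalises $\Gamma$. The map $\gamma r\gamma^{-1}$ is given by \eqref{eq:reflection} with $\gamma e$ in place of $e$. Hence the image of $c_\gamma-1$ lies in the span $\Pi$ of $e$ and $\gamma e$, and
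$$\tr c_\gamma=n+1+(\omega-1)+(\bar\omega-1)+|\omega-1|^2|t(\gamma)|^2.$$
Together with $\det c_\gamma=1$, this gives \eqref{eq:eigen}.

If $|t(\gamma)|\leq1$ then all eigenvalues of $c_\gamma$ have modulus one. In a cocompact lattice such elements have finite order and form finitely many conjugacy classes. So $\Theta(1)$ is finite.

If $|t(\gamma)|>1$ then $\Pi$ has signature $(1,1)$ and $h$ fixes $\Pi^\perp$ pointwise. The eigenvectors of $h$ in $\Pi$ are null, so $e$ and $h^{-1}e$ span $\Pi$. Since $h+h^{-1}=\lambda+\lambda^{-1}$ on $\Pi$ and $t(h^jg)=\ip{ge}{h^{-j}e}$, we obtain \eqref{eq:recurrence} by induction.
\end{proof}

We refer to the elements $h=c_\gamma$ with $|t(\gamma)|>1$ as \textit{translations}.

By local rigidity \cite[Theorem 7.67]{Ra}, we may conjugate $\Gamma$ in $G$ so that its entries lie in a number field. The equations $x\gamma=(r\gamma r^{-1})x$, for $\gamma\in\Gamma$, have algebraic coefficients and determine $r$ up to a scalar. As $r$ has the eigenvalue $1$, its entries are algebraic. Multiplying $e$ by a scalar of modulus one does not change $t$, so we may assume that $e$ is algebraic too. Fix a number field $K$, stable under complex conjugation, which contains all these entries.

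Given a fixed number field and a fixed finite set $S$ of places including the archimedean ones, say that $x$ has \textit{polynomial size} if it is an $S$-integer and $|x|_w\leq X^{O(1)}$ for all $w\in S$. By the product formula, a non-zero number of polynomial size satisfies
\begin{equation}\label{eq:liouville}
X^{-O(1)}\leq|x|_w\leq X^{O(1)}
\end{equation}
at each fixed place $w$. Since $\Gamma$ is cocompact, an element of norm $X^{O(1)}$ is a word of length $O(\log X)$ in fixed generators. For a suitable $S$, its entries therefore have polynomial size.

We need the following standard form of the divisor bound. See Chang \cite{Ch} for an earlier use of such bounds in sum-product problems.

\begin{Lemma}\label{lem:divisor}
A non-zero number has at most $X^{o(1)}$ representations as a product $yy'$ of two numbers of polynomial size.
\end{Lemma}

\begin{proof}
In the ring of $S$-integers, the ideal $(y)$ divides a given ideal of norm $X^{O(1)}$, so there are $X^{o(1)}$ choices for it. Two values of $y$ with the same ideal differ by an $S$-unit satisfying \eqref{eq:liouville} at all $w\in S$. By the unit theorem there are $(\log X)^{O(1)}$ such units.
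\end{proof}

Non-arithmeticity will enter through two known results. The first is Vinberg's criterion; see \cite[Lemma 4.1]{Mo} and \cite[Section 12.2]{DM}.

\begin{Theorem}\label{thm:vinberg}
Suppose that the numbers $\tr\Ad\gamma$, for $\gamma\in\Gamma$, are algebraic integers, and let $K_0$ be the field they generate. If $\sigma(\tr\Ad\Gamma)$ is bounded for every embedding $\sigma:K_0\to\CC$ other than the inclusion, then $\Gamma$ is arithmetic.
\end{Theorem}

The second is due to Benoist \cite{Be1,Be2}.

\begin{Theorem}\label{thm:benoist}
Let $\Delta$ be a Zariski dense subgroup of a Zariski connected semisimple real algebraic group, with Cartan subspace $\mathfrak a$. Then the Jordan projections of the elements of $\Delta$ generate a dense subgroup of $\mathfrak a$, and the smallest closed cone containing them has non-empty interior.
\end{Theorem}

For a place $w$ of $K$, let $\varrho_w(\gamma)$ be the spectral radius of $\gamma$ at $w$, and put
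$$\ell_w(\gamma):=\tfrac12\log\left(\varrho_w(\gamma)\varrho_w(\gamma^{-1})\right).$$
For the usual absolute value we omit the subscript. Then $\ell$ is the translation length, which is the Jordan projection of $G$.

\begin{Lemma}\label{lem:place}
If $\Gamma$ is not arithmetic, then there is a place $v$ of $K$ such that $\ell_v$ is not a constant multiple of $\ell$ on $\Gamma$.
\end{Lemma}

\begin{proof}
Suppose that $\ell_w=s_w\ell$ for every $w$. Since $\det\gamma=1$, the case $s_w=0$ means that all eigenvalues have absolute value one at $w$. At a finite place $\ell_w$ takes values in a discrete subgroup of $\RR$, so Theorem \ref{thm:benoist} forces $s_w=0$. Thus the numbers $\tr\Ad\gamma$ are algebraic integers.

Now let $w$ come from an embedding $\sigma:K\to\CC$. If $s_w=0$ then $\sigma(\tr\Ad\Gamma)$ is bounded. By Theorem \ref{thm:vinberg}, it is enough to show that $\sigma$ fixes every $\tr\Ad\gamma$ when $s_w>0$.

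Let $H_2$ be the identity component of the real Zariski closure of $\sigma(\Gamma)$ in $\SL_{n+1}(\CC)$. It acts irreducibly on $\CC^{n+1}$, so it is semisimple, and its Lie algebra lies in $\fg_\CC$. The real Zariski closure of $\Delta=\{(\gamma,\sigma(\gamma)):\gamma\in\Gamma\}$ therefore has a semisimple Lie algebra $\fh$. Let $\fg'$ be the ideal of $\fh$ complementary to the kernel of the first projection. It is normalised by $\Delta$, and the first projection identifies it with the Lie algebra of $G$.

If the second projection vanished on $\fg'$, a subgroup of finite index in $\Delta$ would be Zariski dense in $G\times H_2$. The relation $\ell=\ell_w/s_w$ would then confine its Jordan projections to the graph of a continuous homogeneous function, contrary to Theorem \ref{thm:benoist}. So the second projection induces a non-zero homomorphism $\fg'\otimes\CC\to\fg_\CC$. This is an isomorphism, because both algebras are simple of the same dimension. Computing the trace of $(\gamma,\sigma(\gamma))$ on $\fg'$ through the two projections gives $\tr\Ad\gamma=\sigma(\tr\Ad\gamma)$.
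\end{proof}

The failure of proportionality can already be seen on translations.

\begin{Lemma}\label{lem:two}
If $\Gamma$ is not arithmetic, then there are a place $v$ and translations $h_1,h_2$ such that
$$\frac{\ell_v(h_1)}{\ell(h_1)}>\frac{\ell_v(h_2)}{\ell(h_2)}.$$
\end{Lemma}

\begin{proof}
Take $v$ from Lemma \ref{lem:place}, and put $\phi(\gamma):=|t(\gamma)|^2=t(\gamma)t(\gamma^{-1})\in K$. We claim that there is a finite set $F\subset\Gamma$ such that, at each fixed place $w$,
\begin{equation}\label{eq:norms}
\max_{a,b\in F}\log^+|\phi(a\gamma b)|_w=\log\left(\|\gamma\|_w\|\gamma^{-1}\|_w\right)+O(1).
\end{equation}
If $\FF=\RR$, then $\phi=t^2$ and $\|\gamma^{-1}\|_w\asymp\|\gamma\|_w$, so this holds because $\Gamma e$ spans. If $\FF=\CC$, let $p$ be the trace-free part of the map $x\mapsto\ip{x}{e}e$. Then $\phi(\gamma)=\frac1{n+1}+\tr(p\gamma p\gamma^{-1})$. The $\Gamma$-conjugates of $p$ span the trace-free matrices, and $\|\Ad\gamma\|_w\asymp\|\gamma\|_w\|\gamma^{-1}\|_w$, so \eqref{eq:norms} follows again. In particular $\phi$ is unbounded, and translations exist.

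Suppose that $\ell_v(h)=s\ell(h)$ for all translations $h$. By \eqref{eq:eigen} we have $\ell_w(c_\gamma)=\log^+|\phi(\gamma)|_w+O(1)$. Since $\Theta(1)$ is finite, it follows that
$$\log^+|\phi(\gamma)|_v=s\log^+\phi(\gamma)+O(1)$$
for all $\gamma\in\Gamma$. Apply this to the elements $a\gamma^jb$, use \eqref{eq:norms}, divide by $j$ and let $j\to\infty$. We obtain $\ell_v(\gamma)=s\ell(\gamma)$ for all $\gamma$, contrary to the choice of $v$.
\end{proof}

\section{Counting matrix coefficients}\label{sec:counting}

In this section and the next we assume that
\begin{equation}\label{eq:few}
|\Theta(X)|\leq X^{f+o(1)}.
\end{equation}
Let $T(X):=\{t(\gamma):\gamma\in\Gamma,\ \|\gamma\|\leq X\}$. Applying Lemma \ref{lem:divisor} to $|t(\gamma)|^2=t(\gamma)t(\gamma^{-1})$, we deduce that
\begin{equation}\label{eq:fewT}
|T(X)|\leq X^{f+o(1)}.
\end{equation}

We will work with elements of norm about $X$ which are built from two halves. Put $Y=X^{1/2}$ and, for a large constant $C$,
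$$\Gamma^*:=\{\gamma\in\Gamma:\|\gamma\|\leq CY,\ |\gamma e|\geq Y\}.$$
Since $\Gamma e$ spans, there is a finite set $F\subset\Gamma$ with $\max_{a\in F}|\gamma ae|\gg\|\gamma\|$ for all $\gamma$. By cocompactness, it follows that $|\Gamma^*|\asymp Y^{fm}$.

\begin{Lemma}\label{lem:slab}
Let $a$ be uniformly distributed in $\Gamma^*$. If $w\in\FF^{n+1}$, $|w|=1$ and $\rho\gg1/Y$, then
$$\PP\left(|\ip{ae}{w}|\leq\rho Y\right)\ll\rho^f.$$
\end{Lemma}

\begin{proof}
All singular values of $a$ except the largest are at most $1$. Hence there is a Euclidean unit vector $\xi$ such that, for every bounded vector $x$, we have $ax=\alpha\xi+O(1)$ with $|\alpha|\ll Y$. For $x=e$ we have $|\alpha|\asymp Y$. So $|\ip{ae}{w}|\leq\rho Y$ implies $|\ip{\xi}{w}|\ll\rho$.

Let $\mathcal O$ be a small neighbourhood of the identity in $G$, so that the sets $a\mathcal O$ are disjoint. If $|\ip{ae}{w}|\leq\rho Y$, then every $g\in a\mathcal O$ satisfies
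\begin{equation}\label{eq:slab}
\|g\|\asymp Y,\qquad|\ip{go}{w}|\ll\rho Y.
\end{equation}
It remains to show that the set defined by \eqref{eq:slab} has Haar measure $O(\rho^fY^{fm})$. Up to a scalar of modulus one, $go=(\cosh s,z\sinh s)$, where $s=\log\|g\|$ and, given $s$, the vector $z$ is uniform on the unit sphere of $\FF^n$. Write $w=(w_0,w')$. If $|w'|\leq1/2$ then \eqref{eq:slab} forces $\rho\gg1$, and there is nothing to prove. Otherwise \eqref{eq:slab} confines the component of $z$ along $w'$ to a ball of radius $O(\rho)$ in $\FF$. In the dimensions under consideration this component has a bounded density, which gives the required bound.
\end{proof}

For $(a,b)\in\Gamma^*\times\Gamma^*$ we always write $g=a^{-1}b$, so that $t(g)=\ip{be}{ae}$. By Lemma \ref{lem:slab}, if $c$ is a small constant then the set
$$\Omega_0:=\{(a,b)\in\Gamma^*\times\Gamma^*:|t(g)|\geq cX\}$$
contains at least half of all pairs. Thus $|\Omega_0|\asymp X^{fm}$. We call $\Omega\subset\Omega_0$ \textit{large} if $|\Omega|\gtrapprox X^{fm}$.

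The next lemma says that the values of $t$ are well spread. Its proof is the energy argument which Kaufman \cite{Ka} used for projections.

\begin{Lemma}\label{lem:spread}
Let $\Omega$ be large, and fix $0<\theta\leq1/2$ and $C\geq1$. Then the values of $t(g)$ on $\Omega$ include $\gtrapprox X^{f\theta}$ points which are pairwise at least $CX^{1-\theta}$ apart.
\end{Lemma}

\begin{proof}
Let $a,b,b'$ be independent and uniform in $\Gamma^*$, and put $\rho=2CX^{-\theta}$. Let $\rho\leq\kappa\ll1$. Lemma \ref{lem:slab}, with $w$ chosen so that $\ip{b'e}{w}=0$, shows that $|be-b'e|\leq\kappa Y$ with probability $O(\kappa^f)$. If $b,b'$ are fixed with $|be-b'e|\asymp\kappa Y$, the same lemma shows that $|\ip{be-b'e}{ae}|\leq\rho X$ with probability $O((\rho/\kappa)^f)$. Summing over dyadic $\kappa$, we get
$$\PP\left(|t(a^{-1}b)-t(a^{-1}b')|\leq\rho X\right)\ll\rho^f\log X.$$

Suppose that a maximal separated set of values has $N$ elements. Then the values of $t(g)$ on $\Omega$ can be partitioned into $N$ sets of diameter at most $\rho X$. By the Cauchy--Schwarz inequality, the probability above is at least $(|\Omega|/|\Gamma^*|^2)^2/N$. Hence $N\gtrapprox\rho^{-f}$.
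\end{proof}

We now use the divisor bound to show that two coefficients are essentially independent.

\begin{Lemma}\label{lem:pairs}
Let $h$ be a fixed translation and let $\Omega$ be large. Then the pair $(t(g),t(hg))$ takes $\gtrapprox X^{2f}$ values on $\Omega$.
\end{Lemma}

\begin{proof}
We first check that the map $(a,b)\mapsto u=ge$ has bounded fibres on $\Omega_0$. On this set $\|g\|\asymp|u|\asymp X$, and since $\ip{u}{u}=1$ we also have $|\ip{o}{u}|\asymp X$. Put
$$q:=\frac{o-\ip{o}{u}u}{(1+|\ip{o}{u}|^2)^{1/2}},\qquad\text{so that}\qquad g^{-1}q=\frac{g^{-1}o-\ip{o}{u}e}{(1+|\ip{o}{u}|^2)^{1/2}}.$$
Then $\ip{q}{q}=-1$ and $|g^{-1}q|\ll1$. So $go$ lies at a bounded hyperbolic distance from a point determined by $u$, and there are $O(1)$ choices for $g$. Moreover, $a^{-1}o$ is within $\log Y+O(1)$ of both $o$ and $go$, while $d(o,go)\geq2\log Y-O(1)$. As triangles are thin, $a^{-1}o$ lies at a bounded distance from the midpoint of $o$ and $go$. This leaves $O(1)$ choices for $(a,b)$. Therefore $u$ takes $\gtrapprox X^{fm}$ values on $\Omega$.

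Extend $w_1=e$ and $w_2=h^{-1}e$ to linearly independent vectors $w_1,\dots,w_m\in\Gamma e$, and let $E$ be their span. Since $E$ contains a plane of signature $(1,1)$, the space $E^\perp$ is positive definite. It is a real plane or a complex line, and we fix an orthonormal basis of it with algebraic entries. In either case, this basis identifies the component of $u$ in $E^\perp$ with a complex number $y$. Both $y$ and $\bar y$ have polynomial size in a fixed number field.

The numbers $\ip{u}{w_1},\dots,\ip{u}{w_m}$ determine the component $u_E$ of $u$ in $E$, and
$$y\bar y=1-\ip{u_E}{u_E}.$$
If the right hand side vanishes then $y=0$, and otherwise Lemma \ref{lem:divisor} leaves $X^{o(1)}$ choices for $y$. So the $m$-tuple $(\ip{u}{w_i})_{i\leq m}$ takes $\gtrapprox X^{fm}$ values on $\Omega$. Its first two entries are $t(g)$ and $t(hg)$. Each of the other $m-2$ entries lies in $T(CX)$, and so takes $\lessapprox X^f$ values by \eqref{eq:fewT}.
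\end{proof}

\section{The main lemma}\label{sec:main}

We use three standard facts from additive combinatorics, all of which can be found in \cite[Chapters 2 and 6]{TV}. Here all sets are finite non-empty subsets of an abelian group.
\begin{enumerate}[(i)]
\item (Balog--Szemer\'edi--Gowers.) Suppose that $|A_1|,|A_2|\leq N$, that $\cG\subset A_1\times A_2$ has at least $N^2/M$ elements, and that $x+y$ takes at most $N$ values for $(x,y)\in\cG$. Then there is $A\subset A_1$ with $|A|\gg M^{-C}N$ and $|A-A|\ll M^CN$.
\item (Pl\"unnecke--Ruzsa.) If $|A-A|\leq M|A|$ then $|kA-kA|\leq M^{2k}|A|$.
\item (Ruzsa's covering lemma.) The set $A$ is covered by at most $|A+B|/|B|$ translates of $B-B$.
\end{enumerate}

\begin{Lemma}\label{lem:Q}
There is a set $A\subset T(CX)$ such that $\{(a,b)\in\Omega_0:t(g)\in A\}$ is large and $Q:=A-A$ satisfies
\begin{equation}\label{eq:doubling}
X^f\lessapprox|A|\leq|kQ|\lessapprox X^f
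\end{equation}
for every fixed $k$. Moreover, for fixed $0<\theta\leq1/2$ and $C\geq1$:
\begin{enumerate}[(a)]
\item $Q$ contains $\gtrapprox X^{f\theta}$ points which are pairwise at least $CX^{1-\theta}$ apart;
\item every ball of radius $CX^{1-\theta}$ in $\FF$ contains $\lessapprox X^{f(1-\theta)}$ points of $Q$.
\end{enumerate}
\end{Lemma}

\begin{proof}
Fix a translation $h$, and choose $T=T(CX)$ to contain $t(g)$, $t(hg)$ and $t(h^2g)$ for all pairs in $\Omega_0$. Let $A_1$ be the set of values which $t(g)$ takes at least $|\Omega_0|/(2|T|)$ times on $\Omega_0$. At least half of $\Omega_0$ has $t(g)\in A_1$. By Lemma \ref{lem:pairs}, this half gives $\gtrapprox X^{2f}$ distinct pairs $(t(g),-U_2t(hg))$. By \eqref{eq:recurrence}, the sum of such a pair is $-t(h^2g)$, which lies in $-T$.

In view of \eqref{eq:fewT}, facts (i) and (ii) give a set $A\subset A_1$ satisfying \eqref{eq:doubling}. The definition of $A_1$ ensures that the pairs with $t(g)\in A$ form a large set. Since $Q$ contains a translate of $A$, part (a) follows from Lemma \ref{lem:spread}.

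For (b), let $B$ be the set of points of $Q$ in the ball. By (a) with $3C$ in place of $C$, the set $2Q$ contains $\gtrapprox X^{f\theta}$ disjoint translates of $B$. Now apply \eqref{eq:doubling}.
\end{proof}

We fix these sets $A$ and $Q$, and put
$$\eta:=\tfrac18,\qquad Q_0:=\{x\in Q:|x|\leq X^{1-2\eta}\}.$$
The set $A$ can be partitioned into $O(X^{2f\eta})$ parts of diameter at most $X^{1-2\eta}$. Taking differences in the largest part shows that
\begin{equation}\label{eq:Q0}
|Q_0|\gtrapprox X^{f(1-2\eta)}.
\end{equation}

\begin{Lemma}\label{lem:main}
Let $h$ be any fixed translation, with $\lambda$ and $U_j$ as in Lemma \ref{lem:commutator}. Put $j=\lfloor\eta\log X/\log\lambda\rfloor$ and $\zeta=U_j^2$. Then
\begin{equation}\label{eq:up}
\zeta Q_0\prec 4Q
\end{equation}
and
\begin{equation}\label{eq:down}
Q\prec 2(Q_0+\zeta Q_0).
\end{equation}
\end{Lemma}

\begin{proof}
Choose $T=T(CX)$ to contain $t(g)$, $t(hg)$ and $t(h^2g)$ for all pairs in $\Omega_0$, and write $\beta=U_2$. Let $\cG$ be the set of values of $(t(g),t(hg))$ on those pairs in $\Omega_0$ with $t(g)\in A$. By Lemmas \ref{lem:pairs} and \ref{lem:Q}, $|\cG|\gtrapprox X^{2f}$. Every $(x,y)\in\cG$ has $x\in A$, $y\in T$ and $\beta y-x\in T$.

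We begin by locating the second coordinates. Call $y$ \textit{popular} if it occurs in at least $|\cG|/(2|T|)$ elements of $\cG$. Popular values account for at least half of $\cG$, and each of them satisfies $|(\beta y-A)\cap T|\gtrapprox X^f$. A maximal family of disjoint sets $\beta y-A$ with $y$ popular therefore has at most $X^{o(1)}$ members. It follows that the numbers $\beta y$, for popular $y$, lie in $X^{o(1)}$ translates of $Q$. So there is $\cG'\subset\cG$ with $|\cG'|\gtrapprox X^{2f}$ which lies in a single translate of the symmetric set
$$W:=Q\times\beta^{-1}Q.$$

For $i\in\{j,j+1\}$, consider the linear form $L_i(x,y):=U_iy-U_{i-1}x$. We have $U_i\asymp\|h^i\|\asymp X^\eta$, so \eqref{eq:recurrence} shows that $L_i(\cG')\subset T(CX^{1+\eta})$. By \eqref{eq:fewT}, some fibre of $L_i$ on $\cG'$ has $\gtrapprox X^{f(1-\eta)}$ elements. Taking differences in this fibre gives
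\begin{equation}\label{eq:kernel}
|\ker L_i\cap2W|\gtrapprox X^{f(1-\eta)}.
\end{equation}
The set $6W$ contains $|L_i(4W)|$ disjoint translates of $\ker L_i\cap2W$, and $|6W|\lessapprox X^{2f}$ by \eqref{eq:doubling}. Hence
\begin{equation}\label{eq:image}
|L_i(4W)|\lessapprox X^{f(1+\eta)}.
\end{equation}

We use \eqref{eq:kernel} for $i=j$ and \eqref{eq:image} for $i=j+1$. Let
$$Z:=\{z\in\FF:(U_jz,U_{j-1}z)\in2W\}.$$
Then $|Z|\gtrapprox X^{f(1-\eta)}$. Also $U_jZ\subset2Q$, so the elements of $Z$ have absolute value $O(X^{1-\eta})$. The identity $U_j^2-U_{j+1}U_{j-1}=1$ gives
$$L_{j+1}(U_jz,U_{j-1}z)=-z,\qquad\text{while}\qquad L_{j+1}(x,0)=-U_jx.$$
Consequently
$$(Z+U_jQ_0)+U_jQ\subset L_{j+1}(4W).$$
The set $Z+U_jQ_0$ has diameter $O(X^{1-\eta})$. By Lemma \ref{lem:Q}(a) with $\theta=2\eta$, the left hand side contains $\gtrapprox X^{2f\eta}$ disjoint translates of it. Thus \eqref{eq:image} yields
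$$|Z+U_jQ_0|\lessapprox X^{f(1-\eta)}\lessapprox|Z|.$$
By the covering lemma, $U_jQ_0\prec Z-Z$. Multiplying by $U_j$ proves \eqref{eq:up}.

It remains to prove \eqref{eq:down}. By \eqref{eq:Q0} and Lemma \ref{lem:Q}(b) with $\theta=4\eta$, the set $Q_0$ contains $\gtrapprox X^{2f\eta}$ points which are pairwise at least $CX^{1-4\eta}$ apart, for any fixed $C$. Since $\zeta\asymp X^{2\eta}$, the symmetric set $R:=Q_0+\zeta Q_0$ contains $\gtrapprox X^{2f\eta}$ disjoint translates of $Q_0$. So $|R|\gtrapprox X^f$. On the other hand, \eqref{eq:up} gives $Q+R\prec6Q$, and hence $|Q+R|\lessapprox|R|$. A second application of the covering lemma gives $Q\prec R-R=2R$.
\end{proof}

\section{Concluding the proof}

\begin{proof}[Proof of Theorem \ref{thm:mirrors}]
Suppose that no such $\delta$ exists. Then \eqref{eq:few} holds, and we have the sets $Q$ and $Q_0$ of Section \ref{sec:main}. Take $v,h_1,h_2$ from Lemma \ref{lem:two} and put $s_i=\ell_v(h_i)/\ell(h_i)$, so that $s_1>s_2\geq0$.

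Let $\lambda_i>1$ be the largest eigenvalue of $h_i$, and extend $v$ to $K(\lambda_1,\lambda_2)$. Then $\max(|\lambda_i|_v,|\lambda_i|_v^{-1})=\lambda_i^{s_i}$. Let $\zeta_i$ be the number given by Lemma \ref{lem:main} for $h_i$. Since $s_1>0$, the formula for $U_j$ in \eqref{eq:recurrence} shows that
\begin{equation}\label{eq:zetas}
|\zeta_1|_v\gg X^{2\eta s_1},\qquad\max(1,|\zeta_2|_v)\ll X^{2\eta s_2}.
\end{equation}

For a real number $\rho$, call a subset of $K$ \textit{$\rho$-small} if it is covered by $X^{o(1)}$ balls of radius $O(X^\rho)$ with respect to $|\cdot|_v$. The sum of two $\rho$-small sets is $\rho$-small, and if $B$ is $\rho$-small and $B'\prec B$ then so is $B'$. The elements of $Q$ and their differences have polynomial size. By \eqref{eq:liouville}, $Q$ is $\rho$-small for some $\rho$. Since $|Q|\gtrapprox X^f$, the same estimate shows that $Q$ is not $\rho$-small when $\rho$ is sufficiently negative.

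Suppose that $Q$ is $\rho$-small. By \eqref{eq:up} for $h_1$, so is $\zeta_1Q_0$, and then \eqref{eq:zetas} shows that $Q_0$ is $(\rho-2\eta s_1)$-small. By \eqref{eq:down} for $h_2$ and \eqref{eq:zetas} again, $Q$ is $(\rho-2\eta(s_1-s_2))$-small. Repeating this a bounded number of times makes $\rho$ as negative as we please. This is a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Let $r$ be a reflection which commensurates $\Gamma$. As $r$ has finite order, the group $\bigcap_ir^i\Gamma r^{-i}$ has finite index in $\Gamma$ and is normalised by $r$. Passing to this subgroup preserves the hypotheses and does not affect arithmeticity. So we may assume that $r$ normalises $\Gamma$, and by Theorem \ref{thm:mirrors} it suffices to verify \eqref{eq:few}.

If $\FF=\RR$ then $\omega=-1$, and Lemma \ref{lem:commutator} gives
$$\tau(c_\gamma)=(2+\lambda+\lambda^{-1})^{1/2}=2|t(\gamma)|.$$
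Under either hypothesis, $|\Theta(X)|\leq|\Tr(\Gamma)\cap[0,2X]|\leq X^{1+o(1)}$. If $\FF=\CC$ then
$$\tau(c_\gamma)=n+1+|\omega-1|^2\left(|t(\gamma)|^2-1\right).$$
So distinct elements of $\Theta(X)$ give distinct traces in a real interval of length $O(X^2)$, and bounded clustering implies that $|\Theta(X)|\ll X^2$.
\end{proof}

\section{Proof of Corollary \ref{cor:lengths}}

Write $M$ as the quotient of hyperbolic space by a torsion-free cocompact lattice $\Gamma\subset\SO_0(n,1)$. The given isometry has a lift which fixes a lift of the hypersurface pointwise. This lift is a reflection $r$ which normalises $\Gamma$.

If $|t(\gamma)|>1$, then $c_\gamma$ has positive eigenvalues on the plane spanned by $e$ and $\gamma e$, and it acts trivially on the orthogonal complement. It therefore represents a closed geodesic with trivial holonomy. By \eqref{eq:eigen}, the length $\ell=\log\lambda$ of this geodesic satisfies $\cosh(\ell/2)=|t(\gamma)|$. The number of distinct lengths in $[0,L]$ obtained in this way is
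$$|\Theta(\cosh(L/2))|-|\Theta(1)|.$$
The second term is finite by Lemma \ref{lem:commutator}, and the result follows from Theorem \ref{thm:mirrors} after decreasing $\delta$. \qed

\begin{thebibliography}{99}

\bibitem{BT} M. Belolipetsky and S. Thomson, \textit{Systoles of hyperbolic manifolds}, Algebr. Geom. Topol. 11 (2011), 1455--1469.

\bibitem{Be1} Y. Benoist, \textit{Propri\'et\'es asymptotiques des groupes lin\'eaires}, Geom. Funct. Anal. 7 (1997), 1--47.

\bibitem{Be2} Y. Benoist, \textit{Propri\'et\'es asymptotiques des groupes lin\'eaires II}, Adv. Stud. Pure Math. 26 (2000), 33--48.

\bibitem{Bo} N. Bogachev, \textit{Proof of the positive trace gap conjecture}, arXiv:2609.29033.

\bibitem{Ch} M.-C. Chang, \textit{Factorization in generalized arithmetic progressions and application to the Erd\H{o}s--Szemer\'edi sum-product problems}, Geom. Funct. Anal. 13 (2003), 720--736.

\bibitem{DM} P. Deligne and G. D. Mostow, \textit{Monodromy of hypergeometric functions and non-lattice integral monodromy}, Publ. Math. IH\'ES 63 (1986), 5--89.

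\bibitem{DPP} M. Deraux, J. R. Parker and J. Paupert, \textit{New non-arithmetic complex hyperbolic lattices}, Invent. Math. 203 (2016), 681--771.

\bibitem{GL} S. Geninska and E. Leuzinger, \textit{A geometric characterization of arithmetic Fuchsian groups}, Duke Math. J. 142 (2008), 111--125.

\bibitem{GPS} M. Gromov and I. Piatetski-Shapiro, \textit{Non-arithmetic groups in Lobachevsky spaces}, Publ. Math. IH\'ES 66 (1988), 93--103.

\bibitem{H1} Y. Hao, \textit{Bounded clustering property characterizes arithmetic nonuniform Kleinian groups}, arXiv:2303.01395.

\bibitem{H2} Y. Hao, \textit{On trace sets of hyperbolic surfaces and a conjecture of Sarnak and Schmutz}, arXiv:2410.05223.

\bibitem{Ka} R. Kaufman, \textit{On Hausdorff dimension of projections}, Mathematika 15 (1968), 153--155.

\bibitem{LS} W. Luo and P. Sarnak, \textit{Number variance for arithmetic hyperbolic surfaces}, Comm. Math. Phys. 161 (1994), 419--432.

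\bibitem{Mo} G. D. Mostow, \textit{On a remarkable class of polyhedra in complex hyperbolic space}, Pacific J. Math. 86 (1980), 171--276.

\bibitem{Ra} M. S. Raghunathan, \textit{Discrete subgroups of Lie groups}, Springer, 1972.

\bibitem{Sa} P. Sarnak, \textit{Arithmetic quantum chaos}, The Schur lectures (1992), Israel Math. Conf. Proc. 8 (1995), 183--236.

\bibitem{Sc} P. Schmutz, \textit{Arithmetic groups and the length spectrum of Riemann surfaces}, Duke Math. J. 84 (1996), 199--215.

\bibitem{TV} T. Tao and V. Vu, \textit{Additive combinatorics}, Cambridge University Press, 2006.

\end{thebibliography}

\end{document}
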